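\documentclass{amsart}
\usepackage{amssymb}
\usepackage{url}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rat}{{\rm rat}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\disc}{disc}

\title[Everywhere good reduction over quadratic fields]{Elliptic curves with everywhere good reduction over quadratic fields of bounded discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the number of real (respectively, imaginary) quadratic fields of absolute discriminant at most $X$ over which some elliptic curve has everywhere good reduction is asymptotic to a positive constant times $X/\sqrt{\log X}$. In particular, almost all quadratic fields carry no such curve. This proves a conjecture of Matschke and Mudigonda, who obtained the asymptotic for curves with rational $j$-invariant under the $abc$ conjecture. Our proof is unconditional, and gives a power-saving bound for the number of irrational $j$-invariants that occur.
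\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counts and theorems}

For $K$ a quadratic field of discriminant $D$, call an elliptic curve over $K$ an \emph{EGR curve} if it has good reduction at every prime of $K$. For $X$ a positive real number, let $N_\pm(X)$ be the number of fields with $0<\pm D\le X$ that carry an EGR curve. Let $N_\pm^\rat(X)$ be the number of these that carry one whose $j$-invariant is rational. We prove the following statements (Theorem~\ref{main}).
\begin{itemize}
\item There are constants $c_\pm>0$ such that $N_\pm(X)\sim N_\pm^\rat(X)\sim c_\pm X/\sqrt{\log X}$.
\item Only $O(X^{1-10^{-9}})$ fields with $|D|\le X$ carry an EGR curve with irrational $j$-invariant.
\item For all but $O(X^{1-10^{-9}})$ primes $p\le X$, neither $\QQ(\sqrt p)$ nor $\QQ(\sqrt{-p})$ carries an EGR curve.
\end{itemize}
Clemm and Trebat-Leder \cite{ctl} deduced the lower bound $N_\pm^\rat(X)\gg X/\sqrt{\log X}$ from a criterion of Setzer \cite{setzer-rational}. Assuming the $abc$ conjecture, Matschke and Mudigonda \cite{mm} proved the asymptotic formula for $N_\pm^\rat(X)$. They conjectured that it persists when all $j$-invariants are allowed, and also raised the problem of removing $abc$ \cite[\S 1.3]{mm}. The first statement above does both. Most of the paper is spent on a count of pairs of cubic polynomials (Theorem~\ref{triples}), to which the problem is reduced by means of the $2$-torsion of a curve and its conjugate.

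\subsection{Background: nonexistence results and integral points}

Tate showed that no elliptic curve over $\QQ$ has everywhere good reduction, and observed that this fails over quadratic fields. A standard example is $y^2+xy+\epsilon^2y=x^3$ with $\epsilon=(5+\sqrt{29})/2$. By work of Setzer \cite{setzer-complex} and Stroeker \cite{stroeker}, an imaginary quadratic field of class number prime to $6$ carries no EGR curve. For real fields there are results on curves with a rational point of order $2$ \cite{comalada}, and nonexistence results for particular fields (e.g., \cite{kida-kagawa}). The infinite families in the nonexistence theorem of \cite{ctl} concern rational $j$-invariants only. We know of no earlier proof that a positive proportion of quadratic fields, or even infinitely many real ones, carry no EGR curve.

The difficulty is that these curves are integral points on varieties that change with $K$, and the known bounds for such points are exponential in a power of $|D|$. The same difficulty arises over $\QQ$. For instance, the recent counts of elliptic curves by discriminant due to Chan and Koymans \cite{chan-koymans}, and of soluble Thue equations with fixed right-hand side due to Faye \cite{faye}, either restrict the size of the solutions or assume a conjecture that does so.

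We begin, as do \cite{setzer-complex} and \cite{kida-kagawa}, with the ramification of $2$-division fields. It attaches to an EGR curve two cubic algebras whose discriminants have product $O(|D|)$. Up to $X$ there are $X^{1+o(1)}$ such pairs, so this alone gives nothing. However, the pairs are described by binary cubic forms, and so can be grouped into short arithmetic progressions. Each curve yields an unusually short vector in a lattice that varies analytically along the progression. We interpolate these vectors by a single polynomial vector, and then show that it can account for very few curves.

Several features of this argument are borrowed. The auxiliary polynomial, and its repeated differentiation by means of a linear differential equation, come from the method of Thue and Siegel \cite{siegel}. The Wronskian that ends the case of large solutions is used as in diophantine approximation over function fields \cite{osgood}. The division of a parameter range into short intervals, each with its own auxiliary polynomial, follows Bombieri--Pila \cite{bombieri-pila} and Heath-Brown \cite{heath-brown}. We also need the bounds of Evertse \cite{evertse} and Bugeaud--Gy\H{o}ry \cite{bugeaud-gyory} for unit equations.

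\subsection{Further questions}

We have made no effort to optimize the saving $10^{-9}$, and we do not know the true order of the number of irrational $j$-invariants. One could also allow bad reduction above a fixed finite set of primes, which would call for $p$-adic norms in section~\ref{sec:norms}. Fields of higher degree seem harder, since the construction of section~\ref{sec:torsion} is special to degree $2$.

\section{Conjugate elliptic curves and their 2-torsion}\label{sec:torsion}

Write $k=\QQ(i)$, $\OO=\ZZ[i]$, and $\omega=e^{2\pi i/3}$. The indices $a,b$ run over $\ZZ/3\ZZ$. Implied constants are absolute, except that they may depend on $\eps$ where it appears.

By a \emph{triple} we mean $(A,B,\kappa)$ with $A,B\in\ZZ$ and $\kappa\in\{\pm1,\pm i\}$. It determines the field $k_0=\QQ(\kappa)$ and the two polynomials
\[
p_\pm(U)=U^3-3AU-2(B\pm1728\kappa).
\]
A \emph{realization} of the triple is a pair of \'etale cubic $k_0$-algebras $L_+,L_-$ with the following properties.
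\begin{enumerate}
\item Some element of $L_\pm$ has characteristic polynomial $p_\pm$. (It need not generate $L_\pm$.)
\item If $\kappa=\pm i$, then $L_-$ is the complex conjugate of $L_+$.
\item The product $\delta_+\delta_-$ is not a square in $k$. Here $\delta_\pm$ is the discriminant of the ring of integers of $L_\pm$ over that of $k_0$, which is defined up to the square of a unit.
\end{enumerate}
The \emph{level} of the realization is the positive integer $|\delta_+\delta_-|$.

\begin{prop}\label{reduction}
\begin{enumerate}
\item\label{red-irr} Let $K$ be a quadratic field whose discriminant $D$ has a prime factor $\ge5$, and let $j$ be the $j$-invariant of an EGR curve over $K$. Then there is a triple with a realization of level $O(|D|)$ such that
\[
\Nm_{K/\QQ}(j)=\kappa^2A^3,\qquad \Nm_{K/\QQ}(j-1728)=\kappa^2B^2.
\]
\item\label{red-rat} Let $r\ne12$ be an integer, and suppose that the squarefree part $d$ of $r^3-1728$ is not $\pm1$. Then $(r^2,r^3-1728,1)$ has a realization of level $O(|d|)$.
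\end{enumerate}
\end{prop}

\begin{proof}
\eqref{red-irr} Let $c_4,c_6,\Delta$ be the invariants of a Weierstrass model of the curve $E$, and let a prime denote conjugation in $K$. Good reduction gives a fractional ideal $\aaa$ with $(\Delta)=\aaa^{12}$, $c_4\in\aaa^4$, and $c_6\in\aaa^6$. If $n$ is the norm of $\aaa$, then
\[
A=c_4c_4'/n^4,\qquad B=c_6c_6'/n^6
\]
are integers, and $\Delta\Delta'=\pm n^{12}$.

The roots $e_a$ of $U^3-3c_4U-2c_6$ generate $K(E[2])$ over $K$. Write $e_a=r\omega^a+s\omega^{-a}$, so that $rs=c_4$, $r^3+s^3=2c_6$, and $(r^3-s^3)^2=-6912\Delta$. Define $e_a',r',s'$ in the same way for the conjugate curve $E'$. Define $\kappa$ by
\[
(r^3-s^3)(r'^3-s'^3)=6912\,\kappa n^6.
\]
Then $\kappa^2=\Delta\Delta'/n^{12}=\pm1$. The two norm formulas follow from $j=c_4^3/\Delta$ and $j-1728=c_6^2/\Delta$.

The group $G_\QQ$ acts on the disjoint union of the two sets of roots, and interchanges the two sets whenever it acts nontrivially on $K$. It therefore acts on the set $\BB$ of the six matchings between them. To a matching we attach the sum of the products of matched roots, divided by $3n^2$. This map is Galois equivariant, and its six values are
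\begin{align*}
u_a&=\frac1{3n^2}\sum_be_be'_{a-b}=\frac{rr'\omega^a+ss'\omega^{-a}}{n^2},\\
v_a&=\frac1{3n^2}\sum_be_be'_{b-a}=\frac{rs'\omega^a+sr'\omega^{-a}}{n^2}.
\end{align*}
Hence $\prod_a(U-u_a)=p_+(U)$ and $\prod_a(U-v_a)=p_-(U)$. The corresponding subsets $\BB_\pm$ of $\BB$ are the orbits under composition with $3$-cycles, so $G_\QQ$ permutes them. Comparing $p_+$ with $p_-$, we see that an element of $G_\QQ$ preserves $\BB_+$ exactly when it fixes $\kappa$. The \'etale $k_0$-algebras $L_\pm$ defined by $\BB_\pm$ thus have the first two properties of a realization.

Let $p\ge5$. If $p\nmid D$, then inertia at $p$ acts trivially on $\BB$, because $E$ and $E'$ have good reduction. If $p\mid D$, then for the same reason inertia acts on the six roots through a single involution, which interchanges the two sets. This involution is itself a matching $\pi$, and it sends a matching $\beta$ to $\pi\beta^{-1}\pi$. Under the identification $\beta\mapsto\pi^{-1}\beta$ of $\BB$ with $S_3$, it becomes inversion, which moves only the two $3$-cycles. So the discriminant of the sextic $\QQ$-algebra defined by $\BB$ has valuation $1$ at $p$.

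The valuations of this discriminant at $2$ and $3$ are bounded, and it equals $\pm\delta_+\delta_-$ if $k_0=\QQ$ and $\pm64\delta_+\delta_-$ if $k_0=k$. Hence $|\delta_+\delta_-|\ll|D|$. Finally, $\delta_+\delta_-$ is not a square in $k$, since some prime $p\ge5$ divides it exactly once.

\eqref{red-rat} Here $p_+=(U-2r)(U+r)^2$, and we take $L_+=\QQ^3$. The polynomial $p_-=U^3-3r^2U-2(r^3-3456)$ has discriminant $864^2(r^3-1728)$, and we take $L_-=\QQ[U]/(p_-)$. Then $\delta_+\delta_-\in d\,\QQ^{\times2}$ is not a square in $k$. Modulo a prime $p\ge5$, the polynomial $p_-$ has no triple root, so inertia acts through a group of order at most $2$ and $p^2\nmid\delta_-$. Therefore $|\delta_-|\ll|d|$.
\end{proof}

Following \cite{ctl}, call an integer $d$ \emph{good} if it is the squarefree part (with sign) of $r^3-1728$ for some integer $r$ such that
\[
2\mid r\ \Longrightarrow\ r\equiv0,4\pmod{16},\qquad 3\mid r\ \Longrightarrow\ r\equiv12\pmod{27}.
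\]
Neither $1$ nor $-1$ is good \cite[\S 2]{ctl}. Our main result, proved in section~\ref{sec:proofs}, is as follows.

\begin{theorem}\label{main}
Let $X\ge2$.
\begin{enumerate}
\item\label{main-irr} {\bf Irrational $j$-invariants:} The EGR curves over all quadratic fields with $|D|\le X$ have altogether $O(X^{1-10^{-9}})$ irrational $j$-invariants.
\item\label{main-rat} {\bf Rational $j$-invariants:} There are $O(X^{1-10^{-9}})$ good $d$ with $|d|\le X$.
\item\label{main-all} {\bf All quadratic fields:} There are constants $c_\pm>0$ such that
\[
N_\pm(X)\sim N_\pm^\rat(X)\sim c_\pm\frac X{\sqrt{\log X}}\qquad(X\to\infty).
\]
\item\label{main-prime} {\bf Prime radicands:} There are $O(X^{1-10^{-9}})$ primes $p\le X$ for which $\QQ(\sqrt p)$ or $\QQ(\sqrt{-p})$ carries an EGR curve.
\end{enumerate}
\end{theorem}

Part \eqref{main-rat} replaces the bound $X^{2/3+o(1)}$ that is derived from $abc$ in \cite{mm}. Its relevance comes from Setzer's criterion \cite{setzer-rational}, as corrected in \cite[Theorem~2.2]{ctl}; we use the formulation of \cite[\S 2.4]{mm}. Put $\epsilon_d=1$ if $d\equiv1\pmod4$, and $\epsilon_d=-1$ otherwise.

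\begin{theorem}[Setzer, Clemm--Trebat-Leder]\label{setzer}
Let $m\ne1$ be squarefree. Then $\QQ(\sqrt m)$ carries an EGR curve with rational $j$-invariant if and only if $m=dn$ for a good $d$ and an integer $n$ satisfying the following conditions.
\begin{enumerate}
\item $\epsilon_dd$ is a square modulo $n$, and $-\epsilon_dn$ is a square modulo $d$.
\item If $d\equiv\pm3\pmod8$, then $m\equiv1\pmod4$.
\item If $d$ is even, then $n\equiv d+1\pmod8$.
\item If $\epsilon_dd<0$, then $m>0$.
\end{enumerate}
\end{theorem}

\section{Preliminaries on binary cubic forms}

To count triples, we need to move the algebras $L_\pm$ in families. We do this through their binary cubic forms.

\subsection{Frames}\label{sec:frames}

Let $F=a_0x^3+a_1x^2y+a_2xy^2+a_3y^3$ be a form over a commutative ring. The Delone--Faddeev correspondence \cite{delone-faddeev,wood} attaches to $F$ a cubic algebra $S_F$ of discriminant $\disc F$, with a basis $1,\alpha_1,\alpha_2$. Its structure constants are universal polynomials in $\ZZ[a_0,\dots,a_3]$, and
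\[
1\wedge\alpha\wedge\alpha^2=F(x,y)\cdot1\wedge\alpha_1\wedge\alpha_2\qquad(\alpha=x\alpha_1+y\alpha_2).
\]
Over a principal ideal domain, every cubic algebra arises in this way, with any prescribed basis modulo scalars. Over a field, $S_F$ is obtained by adjoining a root of $F(x,1)$ provided that $a_0\ne0$.

Let $W\subset\CC^3$ be the plane of vectors with coordinate sum $0$, with its usual Hermitian norm $|\cdot|$. Let $\tau(w)=(w_1-w_0)(w_2-w_0)(w_2-w_1)$. For a linear map $g\colon\CC^2\to W$, write $g_1,g_2$ for the images of the standard basis vectors, and $\det g$ for the determinant with columns $(1,1,1),g_1,g_2$. A \emph{frame} for a complex form $F$ with $\disc F\ne0$ is an isomorphism $g\colon\CC^2\to W$ such that
\begin{equation}\label{frame}
\tau(g\xi)=\det(g)\,F(\xi)\qquad(\xi\in\CC^2).
\end{equation}

Each of the six isomorphisms $S_F\cong\CC^3$ gives a frame, namely $(x,y)\mapsto\alpha-\frac13\Tr\alpha$. There are no others. Indeed, two frames differ by some $h\in\GL(W)$ with $\tau\circ h=\det(h)\tau$. Such an $h$ permutes the three lines on which $\tau$ vanishes, so it is a permutation of the coordinates times a scalar $c$, and then $c^3=c^2$. This description has the following consequences.
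\begin{enumerate}
\item We have $(\det g)^2=\disc F$.
\item The quantities $27\sum_a(g\xi)_a^2$ and $27\prod_a(g\xi)_a$ are universal polynomials over $\ZZ$ in $\xi$ and the coefficients of $F$.
\item If $F$ is defined over $\OO$, then every element of trace $0$ in the $\OO$-algebra $S_F$ maps into $g\OO^2$.
\end{enumerate}

\begin{lemma}\label{connection}
Let $F_t$ be a form of bounded degree in $t$ with coefficients in $\OO[t]$, and let $g(t)$ be a frame for $F_t$ depending holomorphically on $t$. Then $\disc(F_t)\,g(t)^{-1}g'(t)$ has entries in $\OO[t]$ of bounded degree.
\end{lemma}

\begin{proof}
Put $\Gamma=g^{-1}g'$. Differentiating \eqref{frame} gives
\begin{equation}\label{tangent}
\nabla F_t(\xi)\cdot\Gamma\xi-\Tr(\Gamma)F_t(\xi)=\partial_tF_t(\xi).
\end{equation}
The left side is linear in $\Gamma$. At the four elementary matrices, its coefficient vectors are
\[
(2a_0,a_1,0,-a_3),\quad(-a_0,0,a_2,2a_3),\quad(0,3a_0,2a_1,a_2),\quad(a_1,2a_2,3a_3,0).
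\]
Their determinant is $-\disc F_t$, so Cramer's rule gives the claim.
\end{proof}

\subsection{Reduced forms}

Let $L$ be an \'etale cubic algebra over $k_0\in\{\QQ,k\}$, with ring of integers $\OO_L$ of relative discriminant $\delta$. We choose a form $F_L$ over $\OO_{k_0}$ with $S_{F_L}\cong\OO_L$ as follows.
\begin{enumerate}
\item {\bf Field case:} Apply Gauss reduction to the projection of $\OO_L$ to $W$, which is an $\OO_{k_0}$-lattice of rank $2$. (For $k_0=\QQ$ the Hermitian form is real on this lattice.) This gives a basis with $|g_1|\le|g_2|$ and $|\langle g_1,g_2\rangle|\le|g_1|^2/\sqrt2$. The resulting form has $a_0\ne0$, because $\alpha_1$ generates $L$.
\item {\bf Split case:} If $L$ is not a field, write $\OO_L=\OO_{k_0}\times\OO_{k_0}[\beta]$, where $\beta^2+b_1\beta+b_2=0$ and $|b_1|\le2$. The basis $\alpha_1=(1,0)$, $\alpha_2=(0,\beta)$ gives $F_L=-y(x^2+b_1xy+b_2y^2)$, with $\delta=b_1^2-4b_2$.
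\end{enumerate}
In both cases the frames of $F_L$ satisfy
\begin{equation}\label{reduced}
1\ll|g_1|\ll|g_2|,\qquad |g_1||g_2|\asymp|\det g|=|\delta|^{1/2}.
\end{equation}
The first inequality holds because $27\sum_a(g_1)_a^2$ and $27\prod_a(g_1)_a$ lie in $\OO$ and are not both zero.

We also attach to each form over $\OO_{k_0}$ a number $\gamma$, depending only on $k_0$ and $a_0$. If $k_0=\QQ$ or $a_0=0$, put $\gamma=1$. Otherwise, choose $\gamma\in\{1,2+i\}$ so that
\begin{equation}\label{noncube}
(\gamma/a_0)\big/(\bar\gamma/\bar a_0)\quad\mbox{is not a cube in }k.
\end{equation}
This is possible because $(2+i)/(2-i)$ is not a cube. A \emph{run of length $T$} is a set of forms $\{F+t\gamma y^3:t\in\ZZ,\ 0\le t<T\}$.

\begin{lemma}\label{runs}
Let $n_0=[k_0:\QQ]$ and $1\le T\le Z^{1/4}$. The forms $F_L$ with $Z/2<|\delta|\le Z$ can be covered by $O(Z^{n_0}T^{-1}\log2Z)$ runs of length $T$.
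\end{lemma}

\begin{proof}
The elements of $\OO_{k_0}$ in a disc of radius $\rho\gg T$ are covered by $O(\rho^{n_0}/T)$ progressions of difference $\gamma$ and length $T$. This settles the split case, in which $b_1\ll1$ and $b_2\ll Z$.

In the field case, divide into $O(\log2Z)$ classes according to the size of $|g_1|$. In one class, $|g_1|\asymp\rho_1$ and $|g_2|\asymp\rho_2$, with $\rho_1\rho_2=Z^{1/2}$. By \eqref{frame} and \eqref{reduced},
\[
a_0\ll\rho_1^2/\rho_2,\qquad a_1\ll\rho_1,\qquad a_2\ll\rho_2,\qquad a_3\ll\rho_2^2/\rho_1.
\]
If the class is nonempty, then all four bounds are $\gg1$, the first because $a_0\ne0$. The last is $\gg Z^{1/4}$, and their product is $Z$. So $O(Z^{n_0}/T)$ runs cover the class.
\end{proof}

\begin{lemma}\label{continuation}
There is an absolute constant $c>0$ with the following property. Let $g$ be a frame for $F$ satisfying \eqref{reduced}, and let $|\gamma|\le3$. Then for $|t|<c|\delta|^{1/4}$, the form $F+t\gamma y^3$ has a frame $h(t)g$, where $h(t)\in\GL(W)$ is holomorphic, $h(0)=1$, and $|h(t)-1|\le1/2$ in operator norm.
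\end{lemma}

\begin{proof}
The condition on $h$ is
\[
\frac{\tau(hw)}{\det h}=\tau(w)+t\gamma\det(g)\,y(g^{-1}w)^3,
\]
where $y(\cdot)$ is the second coordinate. By \eqref{reduced}, the linear form $y\circ g^{-1}$ has norm $\asymp|g_2|^{-1}$. So the last term is a cubic form on $W$ of size
\[
\ll|t|\,|g_1|/|g_2|^2\ll|t|\,|\delta|^{-1/4}.
\]
The derivative of $h\mapsto(\tau\circ h)/\det h$ at $h=1$ is the linear map on the left of \eqref{tangent}, with $\tau$ in place of $F_t$. It is invertible, since $\tau$ has distinct linear factors. Now apply the inverse function theorem to this fixed map.
\end{proof}

\subsection{Pencils}\label{sec:pencils}

Put $V=W\oplus W$. For $z=(u,v)\in V$, define
\[
Q(z)=\sum_au_a^2-\sum_av_a^2,\qquad\Phi(z)=u_0u_1u_2-v_0v_1v_2.
\]
If $Q(z)=0$, then the monic cubics with roots $u_a$ and $v_a$ differ by a constant, and so
\begin{equation}\label{product}
\prod_b(u_a-v_b)=\Phi(z)\qquad\mbox{for each }a.
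\end{equation}

Let $X$ be large, and take a realization with level in $(X/2,X]$ and $|\delta_+|\ge|\delta_-|$. Its \emph{pair of forms} is $(F_+,F_-)$, where $F_+=F_{L_+}$, and $F_-$ is $F_{L_-}$ if $\kappa=\pm1$ and $\overline{F_+}$ if $\kappa=\pm i$. With $\gamma$ attached to $F_+$, its \emph{pencil} is
\[
F_{+,t}=F_++t\gamma y^3,\qquad
F_{-,t}=\begin{cases}F_-&\mbox{if }\kappa=\pm1,\\ F_-+t\bar\gamma y^3&\mbox{if }\kappa=\pm i.\end{cases}
\]
Put $\delta(t)=\disc(F_{+,t})\disc(F_{-,t})\in\OO[t]$ and $R=X^{1/9}$. Each form that varies has discriminant $\gg X^{1/2}$ in absolute value. So Lemma~\ref{continuation} gives frames for $F_{\pm,t}$ that are holomorphic in a neighborhood of the disc $|t|\le R$; for a constant form we take a constant frame. Let $g(t)\colon\CC^4\to V$ be their direct sum, and let $\det g(t)$ be the product of their determinants. For $t\in\ZZ$ in the disc, put $\Lambda_t=g(t)\OO^4$. We have established the following properties.
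\begin{enumerate}
\item[(P1)] On $|t|\le R$ we have $g(t)=h(t)g(0)$ with $|h(t)^{\pm1}|\le2$. Moreover $|g(0)^{-1}|\ll1$ and $|\det g(t)|^2=|\delta(t)|\asymp X$.
\item[(P2)] The functions $27Q(g(t)\xi)$ and $27\Phi(g(t)\xi)$ are polynomials of bounded degree in $t$ and $\xi$, with coefficients in $\OO$.
\item[(P3)] The matrix $\delta g^{-1}g'$ has entries in $\OO[t]$ of bounded degree.
\end{enumerate}
The direction of the pencil was chosen so that the next lemma holds.

\begin{lemma}\label{nofamily}
Let $\psi\in k[t]^4$. Suppose that $Q(g\psi)$ is identically zero and that $\Phi(g\psi)$ is a nonzero constant. Then $g\psi$ is constant.
\end{lemma}

\begin{proof}
Write $g\psi=(u,v)$. The functions $u_a$ are the three conjugates of an element of trace $0$ in the algebra $S_{F_{+,t}}$ over $k[t]$, and likewise for the $v_b$. If $a_0\ne0$, then over $k(t)$ this algebra is the field $k(\theta)$, where $-\gamma t=F_+(\theta,1)$. If $a_0=0$, it is $k(t)\times k(\theta)$, with $\theta$ defined by the same equation, now quadratic. In either case the integral closure of $k[t]$ in $k(\theta)$ is $k[\theta]$.

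Suppose first that $\kappa=\pm1$ or $a_0=0$. We claim that some $u_a$ and all three $v_b$ lie in a common polynomial ring over $\CC$. If $\kappa=\pm1$, then every $v_b$ lies in $\CC[t]$, and $u_0\in k[\theta]$ for a suitable branch $\theta$. If $\kappa=\pm i$ and $a_0=0$, then some $u_a$ lies in $k[t]$, and every $v_b$ lies in $k[\theta_-]$, where $\theta_-$ is the quadratic irrationality attached to $F_{-,t}$. This proves the claim. By \eqref{product}, the three differences $u_a-v_b$ are units of that ring, hence constant. Their sum is $3u_a$, so $v$ is constant. Then the symmetric functions of the $u_a$ are constant, and so is $u$.

Suppose next that $\kappa=\pm i$ and $a_0\ne0$. If $u\ne0$, it comes from a polynomial in $\theta$ of some degree $n$, with leading coefficient $c\in k^\times$. If $3$ divided $n$, the trace would have leading term $3c(-\gamma t/a_0)^{n/3}$; so $3\nmid n$. The norm $u_0u_1u_2$ has leading term $c^3(-\gamma t/a_0)^n$, and in particular is not constant. The same holds for $v$, with $\bar\gamma/\bar a_0$ in place of $\gamma/a_0$. Since the two norms differ by a nonzero constant, $u$ and $v$ are both nonzero and the two leading terms agree. Thus the $n$th power of the ratio in \eqref{noncube} is a cube in $k$. As $3\nmid n$, this is a contradiction, and this case does not occur.
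\end{proof}

\section{Triples of bounded level}

The first two parts of Theorem~\ref{main} are cases of a single statement about triples. We state it here, together with the proposition on which it rests; both are proved in section~\ref{sec:proofs}.

\begin{theorem}\label{triples}
The number of triples having a realization of level at most $X$ is $O(X^{1-10^{-9}})$.
\end{theorem}

A \emph{vector} of a triple is a point $z=(u,v)\in V$ in which $u$ lists the roots of $p_+$ and $v$ lists those of $p_-$, in any order. It determines the triple, and satisfies
\begin{equation}\label{surface}
Q(z)=0,\qquad\Phi(z)=6912\kappa.
\end{equation}

\subsection{A priori bounds}

Let $M$ be a number field of degree at most $72$, and let $S$ be the set of its places above $2$, $3$, and $\infty$. We use two facts about the solutions of $x+y=1$ in $S$-units of $M$. There are $O(1)$ of them \cite{evertse}. Their absolute logarithmic heights are $O(|\disc M|)$, by \cite{bugeaud-gyory} and the standard bound $O(|\disc M|^{1/2+\eps})$ for the $S$-regulator.

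\begin{lemma}\label{apriori}
\begin{enumerate}
\item A given pair $L_+,L_-$ realizes $O(1)$ triples.
\item There is an absolute constant $c_0>0$ such that, for large $X$, a vector of a triple with a realization of level at most $X$ satisfies $\log|z|\le X^{c_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be generated by $k$ and the images of $L_\pm$ in $\CC$. It has degree at most $72$ and is unramified outside $2\delta_+\delta_-$, so $|\disc M|\le X^{O(1)}$. By \eqref{product}, the nine algebraic integers $x_{ab}=u_a-v_b$ divide $6912$, and hence are $S$-units. For every permutation $\sigma$ we have $\sum_ax_{a,\sigma(a)}=0$. Thus $-x_{ab}/x_{a'b'}$ is part of a solution of the unit equation whenever $a\ne a'$ and $b\ne b'$. Up to sign, every ratio of two of the $x_{ab}$ is a product of at most two such numbers. The relation $x_{00}x_{01}x_{02}=6912\kappa$ then shows that each $x_{ab}$ has $O(1)$ possible values, all of logarithmic height at most $X^{O(1)}$. Since $3u_a=\sum_bx_{ab}$ and $3v_b=-\sum_ax_{ab}$, both claims follow.
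\end{proof}

\subsection{Adapted norms}\label{sec:norms}

Introduce coordinates on $V$ by
\[
u_a=z_{11}\omega^a+z_{22}\omega^{-a},\qquad v_a=z_{12}\omega^a+z_{21}\omega^{-a}.
\]
Then $Q=6(z_{11}z_{22}-z_{12}z_{21})$ and $\Phi=z_{11}^3+z_{22}^3-z_{12}^3-z_{21}^3$. For cube roots of unity $\zeta,\zeta'$, define linear forms $\ell_1,\dots,\ell_4$ by
\[
\begin{pmatrix}\ell_1&\ell_3\\ \ell_4&\ell_2\end{pmatrix}
=\begin{pmatrix}1&\zeta\\1&-\zeta\end{pmatrix}
\begin{pmatrix}z_{11}&z_{12}\\z_{21}&z_{22}\end{pmatrix}
\begin{pmatrix}1&1\\ \zeta'&-\zeta'\end{pmatrix}.
\]
For $Y\ge2$, a \emph{norm of type $Y$} is a norm
\[
\|z\|=\max\big(Y_1^{-1}|\ell_1|,\ Y_1|\ell_2|,\ Y_2^{-1}|\ell_3|,\ Y_2|\ell_4|\big),
\]
where $Y_1,Y_2$ are integer powers of $Y^{1/6}$ lying in $[Y^{-4},Y^4]$. For each $Y$ there are $O(1)$ such norms, and they satisfy
\begin{equation}\label{norms}
Y^{-4}|z|\ll\|z\|\ll Y^4|z|,\qquad|Q(z)|\ll\|z\|^2.
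\end{equation}
The four weights have product $1$. Hence the unit ball has volume $\asymp1$, and the determinant of four vectors is at most a constant times the product of their norms.

\begin{lemma}\label{short}
Let $Y$ be large, and let $z$ satisfy \eqref{surface} and $Y\le|z|<Y^2$. Then $\|z\|\le Y^{-1/3}$ for some norm of type $Y$.
\end{lemma}

\begin{proof}
Since $Q(z)=0$, we can write $(z_{11},z_{12},z_{21},z_{22})=(rr',rs',sr',ss')$, and then $\Phi(z)=(r^3-s^3)(r'^3-s'^3)$. Choose $\zeta$ to minimize $|r-\zeta s|$. The angle between $r$ and $\zeta s$ is then at most $\pi/3$, while for the other two cube roots of unity it is at least $\pi/3$. Hence
\[
|r-\zeta s|\le|r+\zeta s|\asymp\max(|r|,|s|),\qquad|r^3-s^3|\asymp|r+\zeta s|^2|r-\zeta s|,
\]
and these estimates are trivial if $rs=0$. Choose $\zeta'$ likewise for $r',s'$. At $z$ we now have $|\ell_1|\asymp|z|$ and $|\ell_1^2\ell_2|\asymp1$, and both $|\ell_3|$ and $|\ell_4|$ lie between $|\ell_2|$ and $|\ell_1|$. In particular,
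\[
|\ell_1\ell_2|=|\ell_3\ell_4|\asymp|z|^{-1},\qquad|\ell_3/\ell_4|^{\pm1/2}\le|\ell_1/\ell_2|^{1/2}\ll Y^3.
\]
Take $Y_1$ and $Y_2$ within a factor $Y^{1/12}$ of $|\ell_1/\ell_2|^{1/2}$ and $|\ell_3/\ell_4|^{1/2}$, respectively. Then $\|z\|\ll|z|^{-1/2}Y^{1/12}\le Y^{-5/12}$.
\end{proof}

\subsection{Short vectors along a pencil}

From now on, put $\eta=10^{-8}$ and $T=X^\eta$.

\begin{prop}\label{pencil}
Fix a pencil as in section~\ref{sec:pencils}, a number $Y$ with $X^{1/20}\le Y\le\exp(X^{c_0})$, and a norm of type $Y$. Let $\TT$ be a set of integers in $[-T,T]$. Suppose that for each $t\in\TT$ the number $\delta(t)$ is not a square in $k$, and that we are given $z_t\in\Lambda_t$ satisfying \eqref{surface} and $\|z_t\|\le Y^{-1/3}$. If the $z_t$ are distinct, then $\#\TT\ll X^\eps$ for every $\eps>0$.
\end{prop}

The essential point is that the bound is uniform in $Y$.

\section{Proofs of the theorems}\label{sec:proofs}

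We prove Proposition~\ref{pencil} first, then Theorem~\ref{triples}, and finally Theorem~\ref{main}. Throughout, $X$ may be assumed large.

\subsection{Proof of Proposition~\ref{pencil}}

Put
\[
\lambda=\frac{\log Y}{\log X},\qquad n=\lceil80\lambda\rceil,\qquad m=1000n.
\]
Then $1/20\le\lambda\le X^{c_0}$ and $m\le10^5\lambda$. Since $2T\le X^{2\eta}$ and $2T/R\le X^{-1/10}$, we have
\begin{equation}\label{parameters}
(2T/R)^n\le Y^{-8},\qquad(2T)^{2m}\le Y^{0.004}.
\end{equation}
For $P\in\CC[t]^4$, define
\[
\nu(P)=\max_{|t|\le2T}\|g(t)P(t)\|,
\]
where the maximum is over complex $t$.

\subsubsection{Auxiliary polynomials}

We first show that there are $P_1,\dots,P_4\in\OO[t]^4$ of degree less than $m$, linearly independent over $\CC(t)$, such that
\begin{equation}\label{siegel}
\nu(P_1)\nu(P_2)\nu(P_3)\nu(P_4)\le|\det g(0)|\,Y^{1/25}.
\end{equation}

For $P$ of degree less than $m$, write $gP=\sum_{s\ge0}f_st^s$. The map $P\mapsto(f_0,\dots,f_{m-1})$ is block triangular with diagonal blocks $g(0)$. Thus
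\[
\NN(P)=\max_{s<m}\,\varpi_s(2T)^s\|f_s\|,\qquad
\varpi_s=\begin{cases}1&\mbox{if }s<m-n,\\Y^8&\mbox{if }m-n\le s<m,\end{cases}
\]
is a norm on the space of such $P$.

We claim that $\nu(P)\ll m\,\NN(P)$. By (P1) and Cauchy's estimate, the $s$th Taylor coefficients of $h$ and $h^{-1}$ have operator norm at most $2R^{-s}$. Now $g(0)P=h^{-1}\cdot gP$ has degree less than $m$, so its coefficients can be written in terms of $f_0,\dots,f_{m-1}$. Multiplying back by $h$, we obtain
\[
|f_s|\le4m\sum_{l<m}R^{l-s}|f_l|\qquad(s\ge m).
\]
By \eqref{norms}, passing from $|\cdot|$ to $\|\cdot\|$ costs a factor $O(Y^8)$. Therefore
\[
\sum_{s\ge m}(2T)^s\|f_s\|\ll mY^8\NN(P)\sum_{l<m}(2T/R)^{m-l}\varpi_l^{-1}\ll m\,\NN(P).
\]
In the last step we used the weights $\varpi_l$ for $l\ge m-n$, and \eqref{parameters} for $l<m-n$. The terms with $s<m$ contribute at most $m\,\NN(P)$, so the claim follows.

The polynomial vectors with coefficients in $\OO$ form a lattice of rank $8m$ and covolume $1$. For an absolute constant $c>0$, the unit ball of $\NN$ has volume at least
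\[
c^m|\det g(0)|^{-2m}\prod_{s<m}\big(\varpi_s(2T)^s\big)^{-8}\ge c^m|\det g(0)|^{-2m}Y^{-64n}(2T)^{-4m^2}.
\]
By Minkowski's second theorem, the successive minima $\mu_1\le\dots\le\mu_{8m}$ satisfy
\[
(\mu_1\cdots\mu_{8m})^{1/(2m)}\ll|\det g(0)|\,Y^{32n/m}(2T)^{2m}\le|\det g(0)|\,Y^{0.036}.
\]

An $l$-dimensional subspace of $\CC(t)^4$ projects injectively to some $l$ of the coordinates. Its polynomial vectors of degree less than $m$ therefore form a real space of dimension at most $2lm$. So for $l=0,1,2,3$ in turn, we can choose a lattice point $P_{l+1}$ outside the $\CC(t)$-span of $P_1,\dots,P_l$ with $\NN(P_{l+1})\le\mu_{2lm+1}$. The product of these four minima is at most $(\mu_1\cdots\mu_{8m})^{1/(2m)}$. Since $m\ll\log Y$, we obtain \eqref{siegel}.

\subsubsection{Derivatives}

For $P\in\OO[t]^4$, put $P^{[0]}=P$ and
\[
P^{[l+1]}=\delta\,(P^{[l]})'+\delta g^{-1}g'P^{[l]}-l\delta'P^{[l]}.
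\]
By (P3) these lie in $\OO[t]^4$, and by induction
\[
\delta^l(gP)^{(l)}=gP^{[l]}.
\]
Put $c_1=c_0+2$. For an integer $t\in[-T,T]$ and $0\le l\le m$, Cauchy's estimate on the unit disc around $t$ gives
\begin{equation}\label{derivative}
g(t)P^{[l]}(t)\in\Lambda_t,\qquad\|g(t)P^{[l]}(t)\|\le|\delta(t)|^l\,l!\,\nu(P)\le X^{c_1l}\nu(P).
\end{equation}
Here we used $|\delta(t)|\ll X$ and $m\ll X^{c_0}$. Now set
\[
l_0=\lfloor\lambda/(25c_1)\rfloor.
\]
Then $X^{c_1l_0}\le Y^{1/25}$ and $l_0\le m\ll l_0+1$. The last inequality has the following consequence.
\begin{quote}
$(*)$ A nonzero polynomial of degree $O(m)$ vanishes to order greater than $l_0$ at only $O(1)$ points. If $l_0\ge1$, the same holds for order at least $l_0$.
\end{quote}

\subsubsection{Interpolation of the short vectors}

We may assume that $\#\TT$ exceeds any given absolute constant. By $(*)$, there is then some $t_0\in\TT$ at which $\det(P_1,\dots,P_4)$ vanishes to order at most $l_0$. The function $\det(gP_1,\dots,gP_4)$ has the same order at $t_0$. By the Leibniz rule, there are nonnegative integers with $l_1+\dots+l_4\le l_0$ such that the four vectors $g(t_0)P_s^{[l_s]}(t_0)$ form a basis of $V$.

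Since $z_{t_0}\ne0$, we can substitute it for one of these vectors, say the $s$th, and still have a basis. The new basis lies in $\Lambda_{t_0}$, so its determinant is $\det g(t_0)$ times a nonzero Gaussian integer. By (P1), \eqref{derivative}, and \eqref{siegel},
\[
|\det g(0)|\ll Y^{-1/3}\,Y^{1/25}\prod_{s'\ne s}\nu(P_{s'})\le Y^{-1/3+2/25}\,\frac{|\det g(0)|}{\nu(P_s)}.
\]
As $1/3-2/25>1/4$, the nonzero polynomial vector $\psi=P_s$ satisfies
\[
\nu(\psi)\le Y^{-1/4}.
\]
Put $f=g\psi$. We claim that
\begin{equation}\label{parallel}
f^{(l)}(t)\in\CC z_t\qquad\mbox{for all }t\in\TT\mbox{ and }0\le l\le l_0.
\end{equation}

Indeed, by \eqref{derivative}, the vector $z'=\delta(t)^lf^{(l)}(t)$ lies in $\Lambda_t$ and has norm at most $Y^{-1/5}$. By (P2) and \eqref{norms}, the values of $27Q$ at $z_t$, $z'$, and $z_t+z'$ are Gaussian integers of absolute value less than $1$, so they vanish. If $z'$ were not proportional to $z_t$, then the quadratic form $Q\circ g(t)$ on $k^4$ would have a totally isotropic plane, and its determinant would be a square in $k$. But for a frame of a form $F$, the sum of the squares of the coordinates has Gram determinant $\disc(F)/3$. So $Q\circ g(t)$ has determinant $\delta(t)/9$, which is not a square. This proves \eqref{parallel}.

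A complex line through the origin contains at most three solutions of $\Phi(z)=6912\kappa$. It therefore remains to show that all but $O(X^\eps)$ of the $z_t$ lie on one such line. There are two cases.

\subsubsection{First case: $l_0\ge1$}

By \eqref{parallel}, the function $f\wedge f'$ vanishes to order at least $l_0$ at each point of $\TT$. Since
\[
\delta\,f\wedge f'=g\psi\wedge g\psi^{[1]},
\]
so does $\psi\wedge\psi^{[1]}$, whose coordinates are polynomials of degree $O(m)$. As $\#\TT$ is large, $(*)$ forces $f\wedge f'=0$ identically. Hence $f$ takes its values in a fixed line $\CC z_*$. By $(*)$ again, for all but $O(1)$ of the $t\in\TT$, some $f^{(l)}(t)$ with $l\le l_0$ is nonzero. For these $t$, \eqref{parallel} gives $z_t\in\CC z_*$.

\subsubsection{Second case: $l_0=0$}

Here $m=O(1)$ and $Y\le X^{O(1)}$. By (P1) and \eqref{norms}, the coefficients of $\psi$ have absolute value at most $X^{O(1)}$. Write $\psi=\phi\psi_0$, where $\phi\in\OO[t]$, $\psi_0\in\OO[t]^4$, and the coordinates of $\psi_0$ have no common factor in $k[t]$. Mahler measure is multiplicative, and that of $\phi$ is at least $1$, so the coefficients of $\psi_0$ obey the same kind of bound. Solving for a B\'ezout identity by Cramer's rule, we find a nonzero $J\in\OO$ with $|J|\le X^{O(1)}$ in the ideal of $\OO[t]$ generated by the coordinates of $\psi_0$.

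Discard the $O(1)$ zeros of $\phi$ from $\TT$. For the remaining $t$, \eqref{parallel} gives a primitive vector $\xi_t\in\OO^4$ and elements $I_t,J_t\in\OO$ with
\[
z_t=I_t\,g(t)\xi_t,\qquad\psi_0(t)=J_t\,\xi_t.
\]
Then $J_t$ divides $J$, and by (P2) and \eqref{surface}, $I_t$ divides $27\cdot6912$. By the divisor bound, $J_t/I_t$ takes $O(X^\eps)$ values, all nonzero. Moreover,
\[
Q(g(t)\psi_0(t))=0,\qquad\Phi(g(t)\psi_0(t))=6912\kappa\,(J_t/I_t)^3.
\]
The left sides are polynomials in $t$ of bounded degree. So either $\#\TT\ll X^\eps$, or the first is identically zero and the second is a nonzero constant. In the latter event, Lemma~\ref{nofamily} shows that $g\psi_0$ is a constant vector $z_*$, and the remaining $z_t$ all lie in $\CC z_*$.

Proposition~\ref{pencil} is now proved. \qed

\subsection{Proof of Theorem~\ref{triples}}

By dyadic summation, it suffices to show that $O(X^{1-\eta+\eps})$ triples have a realization with level in $(X/2,X]$. Replacing $\kappa$ by $-\kappa$ interchanges $p_+$ and $p_-$, so we may assume that $|\delta_+|\ge|\delta_-|$. Fix $\kappa$, and fix one such realization for each triple. We discard the triples whose vectors satisfy $|z|<X^{1/10}$. These have $A\ll X^{1/5}$ and $B\ll X^{3/10}$, so there are $O(X^{1/2})$ of them.

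Cover the forms $F_+$ by runs of length $T$, using Lemma~\ref{runs}, and assign each form to one run. Sort the triples into classes according to this run and, if $\kappa=\pm1$, according to $F_-$ as well. If $\kappa=\pm i$, then $|\delta_+|\asymp X^{1/2}$, and there are $O(XT^{-1}\log X)$ classes. Suppose that $\kappa=\pm1$ and $Z/2<|\delta_+|\le Z$, where $X^{1/2}\ll Z\ll X$. There are $O(ZT^{-1}\log X)$ runs. Since $|\delta_-|\le2X/Z$, Lemma~\ref{runs} with runs of length $1$ leaves $O(XZ^{-1}\log X)$ choices of $F_-$. In all, the number of classes is
\[
O\big(XT^{-1}(\log X)^3\big).
\]

Consider a nonempty class, and take the pencil of one of its members. The pair of forms of any member is $(F_{+,t},F_{-,t})$ for some integer $t\in[-T,T]$, and then $\delta(t)$ is not a square in $k$. By Lemma~\ref{apriori}, each $t$ belongs to $O(1)$ triples; keep one of them. By section~\ref{sec:frames}, this triple has a vector $z_t\in\Lambda_t$. Different $t$ belong to different triples, so the $z_t$ are distinct.

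Let $Y$ be the number of the form $2^{2^s}$ with $Y\le|z_t|<Y^2$. By Lemma~\ref{apriori}, we have $X^{1/20}\le Y\le\exp(X^{c_0})$, which allows $O(\log X)$ values of $Y$. By Lemma~\ref{short}, $\|z_t\|\le Y^{-1/3}$ for one of the $O(1)$ norms of type $Y$. Proposition~\ref{pencil} now shows that the class has $O(X^\eps\log X)$ members. Multiplying by the number of classes gives the required bound. \qed

\subsection{Proof of Theorem~\ref{main}, parts \eqref{main-irr}, \eqref{main-rat}, and \eqref{main-prime}}

Finitely many quadratic fields are unramified outside $6$, and by Shafarevich's theorem they contribute finitely many $j$-invariants. Over any other field, the triple in Proposition~\ref{reduction}~\eqref{red-irr} determines the norms of $j$ and $j-1728$, and hence determines $j$ up to conjugation. So part \eqref{main-irr} follows from Theorem~\ref{triples}. Part \eqref{main-rat} follows in the same way from Proposition~\ref{reduction}~\eqref{red-rat}, since that triple determines $d$.

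An irrational $j$ generates its field, so part \eqref{main-irr} also bounds the number of fields on which such a $j$ occurs. In particular,
\begin{equation}\label{difference}
0\le N_\pm(X)-N_\pm^\rat(X)\ll X^{1-10^{-9}}.
\end{equation}
If $\QQ(\sqrt{\pm p})$ carries an EGR curve with rational $j$-invariant, then by Theorem~\ref{setzer} one of $p$ and $-p$ is good. Thus part \eqref{main-prime} follows from parts \eqref{main-irr} and \eqref{main-rat}. \qed

\subsection{Proof of Theorem~\ref{main}, part \eqref{main-all}}

By \eqref{difference}, we need only treat $N_\pm^\rat(X)$. We follow the plan of \cite{mm}, with part \eqref{main-rat} in place of the $abc$ conjecture. Fix the sign of $D$. For good $d$, let $\KK_d$ be the set of fields of that sign which satisfy Theorem~\ref{setzer} with this $d$. Let $\chi_d$ be the character of $\QQ(\sqrt{\epsilon_dd})$. It is nonprincipal, because $d\ne\pm1$, and its conductor divides $4d$.

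\subsubsection{Large $d$}

For a multiplicative function $w$ with values in $[0,1]$, we have \cite{halberstam-richert}
\[
\sum_{n\le x}w(n)\ll\frac x{\log x}\exp\Big(\sum_{p\le x}\frac{w(p)}p\Big)\qquad(x\ge2).
\]
Apply this to the indicator function of the squarefree $n$ whose odd prime factors all satisfy $\chi_d(p)=1$. Then $w(p)\le(1+\chi_d(p))/2$ for odd $p$, and
\[
\sum_{p\le x}\frac{\chi_d(p)}p=\log L\Big(1+\frac1{\log x},\chi_d\Big)+O(1)\le\log\log(4|d|)+O(1).
\]
Taking $x=X/|d|$, we find that for $|d|\le\sqrt X$ the number of fields in $\KK_d$ with $|D|\le X$ is
\[
\ll\frac{\sqrt{\log(4|d|)}}{|d|}\cdot\frac X{\sqrt{\log X}}.
\]
For larger $d$ it is trivially $O(X/|d|)$. By part \eqref{main-rat} and partial summation, the sum of $\sqrt{\log(4|d|)}/|d|$ over good $d$ converges, and the sum of $X/|d|$ over good $d$ with $|d|>\sqrt X$ is $o(X/\sqrt{\log X})$. Hence
\begin{equation}\label{tail}
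\lim_{Z\to\infty}\ \limsup_{X\to\infty}\ \frac{\sqrt{\log X}}X\,\#\Big\{K\in\bigcup_{|d|>Z}\KK_d:|D|\le X\Big\}=0.
\end{equation}

\subsubsection{Bounded $d$}

Take good integers $d_1,\dots,d_l$ with $l\ge1$, and put $q=16(d_1\cdots d_l)^2$. Let $G\subset(\ZZ/q\ZZ)^\times$ be the common kernel of the characters $\chi_{d_1},\dots,\chi_{d_l}$, and let $e\ge2$ be its index. Write a squarefree $m$ of the given sign as $\pm m_0m_1$, where $m_0\mid q$ and $m_1$ is prime to $q$. For fixed $m_0$, the field $\QQ(\sqrt m)$ lies in $\KK_{d_1}\cap\dots\cap\KK_{d_l}$ exactly when every prime factor of $m_1$ lies in $G$, and $m_1$ lies in a certain set of classes modulo $q$. The ratio $|D|/m_1$ is constant on each class.

For a character $\chi$ modulo $q$, consider the product of $1+\chi(p)p^{-s}$ over the primes in $G$. Up to a factor that is holomorphic and nonzero for $\operatorname{Re}s>1/2$, it equals $\prod_{\chi'}L(s,\chi\chi')^{1/e}$, where $\chi'$ runs over the characters trivial on $G$. The principal character occurs here exactly when $\chi$ is trivial on $G$. By orthogonality and the Selberg--Delange method \cite[Chapter~II.5]{tenenbaum}, each class in $G$ contains
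\[
(c+o(1))\,x(\log x)^{1/e-1}
\]
squarefree integers $m_1\le x$ with all prime factors in $G$, for some constant $c>0$.

Since $e\ge2$, the number of fields in $\KK_{d_1}\cap\dots\cap\KK_{d_l}$ with $|D|\le X$, divided by $X/\sqrt{\log X}$, tends to a finite limit. By inclusion-exclusion, the same is true of $\bigcup_{|d|\le Z}\KK_d$; call that limit $c_\pm(Z)$. These limits increase with $Z$. By \eqref{tail}, they tend to a finite number $c_\pm$, and
\[
N_\pm^\rat(X)=(c_\pm+o(1))\frac X{\sqrt{\log X}}.
\]
Finally, $c_\pm>0$ by the lower bound $N_\pm^\rat(X)\gg X/\sqrt{\log X}$ of \cite[Theorems~1.1 and~1.2]{ctl}, which comes from $d=2$ for real fields and $d=37$ for imaginary fields. This proves Theorem~\ref{main}. \qed

\section{Comparison with the tables}

We close by setting Theorem~\ref{main} beside Matschke's tables of EGR curves, which are complete under the generalized Riemann hypothesis. The counts in Table~\ref{data} are those reported in \cite[\S 1.1]{mm}.

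\begin{table}[ht]
\caption{Quadratic fields with $|D|\le20000$ carrying an EGR curve.}
\label{data}
\begin{tabular}{c|c|c}
&some $j$-invariant&some rational $j$-invariant\\
\hline
real&852&728\\
imaginary&97&97
\end{tabular}
\end{table}

Under $abc$, Matschke and Mudigonda express $c_\pm$ as series over the good integers, whose partial sums give $c_+\ge0.1255$ and $c_-\ge0.01109$. With these values, the main terms at $X=20000$ are about $797$ and $70$. In this range, about one in seven of the real fields that carry an EGR curve carry only curves with irrational $j$-invariant. By \eqref{difference} this proportion tends to zero, although our exponent is far too weak to account for the data at this size.

\end{document}
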